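# Derived-from-Anosov diffeomorphisms of $\mathbb T^3$: the Bernoulli property and the exact range of Lyapunov spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every volume-preserving $C^2$ partially hyperbolic diffeomorphism of $\mathbb T^3$ homotopic to an Anosov automorphism is Bernoulli, even when its center exponent vanishes. In each such homotopy class we also determine all Lyapunov spectra of volume-preserving absolutely partially hyperbolic diffeomorphisms, and realize each of them by a real-analytic map.

## 1. Introduction

Let $M$ be a closed connected 3-manifold with a normalized smooth volume $m$. A diffeomorphism is *conservative* if it preserves $m$. It is *partially hyperbolic* if there are an invariant splitting into continuous line bundles $E^s\oplus E^c\oplus E^u$, a metric and $\theta<1$ such that
$$s_1\le\theta\min(1,a_1),\qquad \max(1,a_1)\le\theta u_1 .$$
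Here $s_n(x),a_n(x),u_n(x)$, for $n\in\mathbb Z$, are the norms of $Df^n(x)$ on the three bundles. It is *absolutely* partially hyperbolic if moreover $\max s_1<\min a_1$ and $\max a_1<\min u_1$. It is *accessible* if any two points are joined by a path of stable and unstable segments. We write $\lambda^u=\int\log u_1\,dm$, and similarly $\lambda^c,\lambda^s$. When $f$ is ergodic these are the Lyapunov exponents of almost every point.

### Previous results

Ponce and Tahzibi [PT], using the perturbation of Baraviera and Bonatti [BB], constructed conservative absolutely partially hyperbolic diffeomorphisms of $\mathbb T^3$, isotopic to Anosov automorphisms, whose center exponent is zero or has the opposite sign to that of the automorphism. They needed special automorphisms with center exponent close to zero. They left open the ergodicity of the examples with $\lambda^c=0$. Later work went in two directions.

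*Ergodic properties.* Gan and Shi [GS], building on Hammerlindl and Ures [HU], proved that a conservative $C^2$ partially hyperbolic diffeomorphism in an Anosov class on $\mathbb T^3$ is accessible or Anosov. It therefore has the K-property [BW], and is Bernoulli if $\lambda^c\ne0$ [Pe]. Ponce, Tahzibi and Varão [PTV] obtained the Bernoulli property assuming absolute continuity of the center-stable or center-unstable foliation, according to the sign of the linear center exponent. Exponential mixing also implies Bernoulli [DKR]. See [Dou] for a recent account of the difficulties caused by zero exponents.

*Possible spectra.* Micena and Tahzibi [MT] showed that $\lambda^u$ and $|\lambda^s|$ cannot exceed their linear values. Bochi, Katok and Rodriguez Hertz [BKR, Theorem 1.7] determined the spectra of conservative $C^\infty$ Anosov diffeomorphisms of $\mathbb T^3$ with a pointwise dominated splitting into lines. They remark [BKR, §1.7.1] that their construction can be carried across $\lambda^c=0$. It does not give absolute partial hyperbolicity, which is the setting of [PT].

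### New results

**Theorem A.** *Every conservative $C^2$ partially hyperbolic diffeomorphism of $\mathbb T^3$ homotopic to an Anosov automorphism is Bernoulli.*

An Anosov class contains partially hyperbolic maps exactly when its matrix has eigenvalues of three different moduli [Po].

**Theorem B.** *Let $A\in GL(3,\mathbb Z)$ be hyperbolic, with eigenvalues of moduli $e^{\lambda_1}>e^{\lambda_2}>e^{\lambda_3}$. A triple $\xi_1>\xi_2>\xi_3$ with sum zero is the Lyapunov spectrum of a conservative $C^2$ absolutely partially hyperbolic diffeomorphism homotopic to $A$ if and only if*
$$\lambda_3\le\xi_3<\lambda_2<\xi_1\le\lambda_1 .\tag{1}$$
*Each such triple is realized by a real-analytic Bernoulli diffeomorphism of this kind, isotopic to $A$.*

Solving these inequalities, and using Pesin's entropy formula and the $C^1$-continuity of $\lambda^c$, gives sharp forms of both theorems of [PT] in every class.

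**Corollary.** *Among conservative $C^2$ absolutely partially hyperbolic diffeomorphisms homotopic to $A$:*

1. *The center exponent takes exactly the values in $(-\lambda_1/2,\,-\lambda_3/2)$. In particular, its sign is opposite to that of $\lambda_2$ on a nonempty $C^1$-open set.*
2. *Maps with zero center exponent exist and are all Bernoulli. Their entropies with respect to volume fill exactly the interval $\big(|\lambda_2|,\,\min(\lambda_1,-\lambda_3)\big]$.*

Theorem A follows from a result valid on any closed 3-manifold.

**Theorem C.** *Let $f$ be an accessible conservative $C^2$ partially hyperbolic diffeomorphism of $M$ with $\sup_{x\in M,\,n\in\mathbb Z}a_n(x)=\infty$. Then $f$ is Bernoulli.*

We do not treat the case of bounded $a_n$, which does not occur in Anosov classes.

### Method

Following Ornstein and Weiss [OW], we couple unstable segments, in the style of standard pairs [Do]. When $\lambda^c=0$, coupled orbits may eventually separate. We show that they stay together for an *infinite expected time*. The time spent recoupling is then negligible, so no rate of mixing is needed. The model is the non-integrability of first passage times of mean-zero sums (compare [AGP]). The main work is to rule out a slow accumulation of distortion, and accessibility is used there.

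The construction for Theorem B uses a Rokhlin tower, as in [BKR]. Their iterated small perturbations are replaced by a single high-frequency shear.

## 2. Conventions and standard facts

In Sections 2–6.2, $f$ satisfies the hypotheses of Theorem C. Positive constants $c,C$ depend only on $f$ and on the fixed choices below. The symbol $\asymp$ means equality up to such factors. Since $f$ is conservative, $s_na_nu_n\asymp1$. We write $W^u_r(x)$ for the unstable segment of radius $r$ about $x$, and $|\cdot|$ for length in a leaf.

The invariant bundles are Hölder, and local stable and unstable leaves depend Hölder continuously on their base points [BP, PSW]. Fix $\alpha\in(0,1)$ that is a Hölder exponent for all of these, and so small that
$$\Lambda:=(\max a_1/\min a_1)^\alpha<\theta^{-1}.$$
For $b\in\{s,a,u\}$ we have the distortion bound
$$\Big|\log\frac{b_n(x)}{b_n(y)}\Big|\le C\sum_{k=0}^{n-1}d(f^kx,f^ky)^\alpha .\tag{2}$$
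Put
$$w_k=a_k^\alpha,\qquad Z_n=w_0+\dots+w_n .$$

On an unstable segment $W$, let $m_W$ be the probability whose density at $z$ is proportional to $\prod_{k\ge1}u_1(f^{-k}x)/u_1(f^{-k}z)$, where $x\in W$ is arbitrary. These measures are compatible with restriction, and $f_*m_W=m_{fW}$. By absolute continuity, they are the conditional measures of $m$ on any measurable partition into unstable segments [BP, LY].

Fix $\ell>0$ so small that the following hold for both $f$ and $f^{-1}$.

- If $|f^nW|\le5\ell$, each $w_k$ with $0\le k\le n$ varies on $W$ by a factor at most $5/4$.
- The density of $m_W$ varies by a factor at most $5/4$ on subsegments of length at most $5\ell$.
- On unstable segments of length at most $10\ell\|Df\|$, leaf distance and ambient distance agree up to a factor $1.01$.

Let $I_y=W^u_\ell(y)$, and let $\mathcal A^u\varphi(y)$ be the average of $\varphi$ over $I_y$ with respect to length. Call a finite measure $\nu$ *$u$-regular* if $\nu(\mathcal A^u\varphi)\asymp\nu(\varphi)$ for all Borel $\varphi\ge0$. Define $\mathcal A^s$ and *$s$-regular* likewise. By absolute continuity $m$ is regular in both senses, also with $2\ell$ in place of $\ell$.

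For each $I=I_y$ choose successively finer partitions $\mathcal J_0=\{I\},\mathcal J_1,\dots$ into segments, with $2\ell\le|f^nJ|\le4\ell$ for $J\in\mathcal J_n$. Segments are closed, and common endpoints are ignored.

Given $K,N\ge1$, follow each branch of this tree until the first $n$ for which $\min_JZ_n>K$ or $n=N$. The resulting segments $J$, of generations $n(J)$, form a finite partition $\mathcal S(y,K,N)$ of $I$. It satisfies $\max_JZ_{n(J)}\le CK$ and
$$x\in J,\quad n\le N,\quad Z_n(x)\le K\quad\Longrightarrow\quad n\le n(J).\tag{3}$$

## 3. Matching nearby unstable segments

**Lemma 1.** *There are $C_0,\delta_0>0$ such that, if $d(x,y)\le r$ and $r^\alpha\le\delta_0$, then some $x^*\in W^u_{C_0r}(y)$ satisfies*
$$d(f^kx,f^kx^*)\le C_0\,r\,a_k(x)\quad\text{for all }k\ge0\text{ with }r^\alpha Z_k(x)\le\delta_0 .$$

*Proof.* Take a $C^1$ chart, with uniform bounds, in which the local unstable leaf of $y$ is the vertical axis and $E^s\oplus E^c$ has bounded slope over the horizontal plane. By Peano's theorem, the horizontal segment from $x$ to the axis lifts to a curve $\gamma$ tangent to $E^s\oplus E^c$, of length at most $Cr$. Let $x^*$ be its endpoint.

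We have $|f^k\gamma|\le C'r\max_\gamma a_k$. Take $C_0\ge2C'$ large. If $|f^j\gamma|\le C_0ra_j(x)$ for all $j<k$, then (2) gives $\max_\gamma a_k\le2a_k(x)$, provided $\delta_0$ is small. The lemma follows by induction. ∎

**Lemma 2.** *For every $\varepsilon\in(0,\frac12]$ there is $\delta>0$, independent of $y,K,N$, with the following property. If $d(y,y')\le\delta K^{-1/\alpha^2}$, there is a segment $I'\subset W^u_{2\ell}(y')$ of length at least $\ell$, partitioned into segments $J'$ indexed by $J\in\mathcal S(y,K,N)$, such that, with $n=n(J)$:*

*(a) $|m_{I'}(J')/m_{I_y}(J)-1|\le\varepsilon$ and $\ell\le|f^nJ'|\le5\ell$;*

*(b) for $z\in J$, $z'\in J'$ and $0\le k\le n$,*
$$\tfrac12\le w_k(z')/w_k(z)\le2,\qquad d(f^kz,f^kz')\le\varepsilon+C\theta^{n-k}.$$

*Proof.* Here $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in all other data.

Each point of $I_y$ is within $r=C\delta^\alpha K^{-1/\alpha}$ of a point of $I_{y'}$, and $r^\alpha K=o(1)$. To each division point $x$ of $\mathcal S(y,K,N)$, including the ends of $I_y$, Lemma 1 assigns a point $x^*\in W^u_{2\ell}(y')$. Whenever $x$ is an endpoint of $J$,
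$$\sum_{k=0}^{n(J)}d(f^kx,f^kx^*)^\alpha=o(1).\tag{4}$$
For $J=[x_1,x_2]$, let $J'$ be the segment between $x_1^*$ and $x_2^*$.

By induction, $|f^kJ'|\le5\ell$ for $k\le n$. Indeed, the bound at time $k-1$ makes $f^kJ'$ short enough that its length is at most $1.01$ times the distance between its endpoints. That distance is at most $4\ell+o(1)$.

Orient the two initial leaves compatibly. By (4), their orientations remain compatible along the orbits of $x_1$ and $x_1^*$ up to time $n$. Since $|f^nJ|\ge2\ell$, the segments $f^nJ$ and $f^nJ'$ are $o(1)$-close in $C^1$, with their endpoints in the same order. Thus $x_1^*<x_2^*$, and the $J'$ partition a segment $I'$ that is $o(1)$-close to $I_y$.

Let $\mu_x$ be the leaf measure from Section 2, normalized to have density $1$ at $x$. Then
$$m_{I_y}(J)=\frac{\mu_{f^nx_1}(f^nJ)}{u_n(x_1)\,\mu_{x_1}(I_y)},$$
and likewise for $J'$. Each of the three terms changes by a factor $1+o(1)$, by (2), (4) and continuity of the densities. This proves (a). Part (b) follows from (2), (4), the choice of $\ell$ and backward contraction along unstable leaves. ∎

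## 4. A non-existence lemma

**Lemma 3.** *There is no probability $\nu$ that is both $u$-regular and $s$-regular and satisfies $\nu(fE)=\int_Ew_1\,d\nu$ for all Borel sets $E$.*

The proof transports densities along stable and unstable paths, in the spirit of [BW].

*Proof.* Suppose $\nu$ exists. We first note a comparison principle for Borel sets $B,P$. Suppose $|P\cap W^u_{\ell/2}(y)|\ge t$ for all $y\in B$, and $|B\cap W^u_\ell(z)|\le t'$ for all $z$. Then $\mathcal A^u1_B\le4(t'/t)(\mathcal A^u)^21_P$ pointwise, so
$$\nu(B)\le C(t'/t)\,\nu(P).\tag{5}$$
The same holds for stable leaves. Write $D(x,r)=\nu(B(x,r))$.

*Step 1.* We claim that, if $r^\alpha Z_n(x)$ is less than a small fixed constant, then
$$D(x,r)\le Ca_n^{-3-\alpha}D(f^nx,Cra_n),\qquad D(f^nx,ra_n)\le Ca_n^{3+\alpha}D(x,Cr),\tag{6}$$
where all cocycles are evaluated at $x$. Let
$$P=\{z:\ d(f^kz,f^kx)\le(C_0+1)ra_k\ \text{ for }0\le k\le n\}.$$
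By (2), the functions $s_n,a_n,u_n$ are constant on $P$ up to bounded factors.

For $y\in B(x,r)$, take $x^*$ from Lemma 1 and put $\Gamma=f^{-n}W^u_{ra_n}(f^nx^*)$. Since $u_1>a_1(f^kx)$ near $f^kx$, backward induction gives $f^k\Gamma\subset W^u_{ra_k}(f^kx^*)$. Hence $\Gamma\subset P\cap W^u_{\ell/2}(y)$ and $|\Gamma|\ge cra_n/u_n$. By (5),
$$D(x,r)\le C(u_n/a_n)\,\nu(P).$$
The hypothesis on $\nu$ gives $\nu(P)\le Ca_n^{-\alpha}\nu(f^nP)$.

Two points of $f^nP$ on one local stable leaf remain close for $n$ backward steps, so by induction they remain on one local stable leaf. Consequently $f^nP$ meets each $W^s_\ell(z)$ in a set of length at most $Crs_n$. The stable version of (5) gives
$$\nu(f^nP)\le C(s_n/a_n)\,D\big(f^nx,(C_0+2)ra_n\big).$$
Since $u_ns_n\asymp a_n^{-1}$, these three estimates prove the first inequality in (6). The second is the first applied to $f^{-1}$ at $f^nx$ with radius $ra_n$. The smallness condition is the same.

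*Step 2.* Let $y\in W^s_\ell(x)$. Then $a_k(y)\asymp a_k(x)$ and $d(f^kx,f^ky)\le Cs_k(x)$ for $k\ge0$.

For small $r$, let $n$ be the least positive integer with $s_n(x)\le ra_n(x)$. Then $r\asymp s_n/a_n$, so for $0\le k\le n$,
$$ra_k\le Cs_k\,\frac{s_n/s_k}{a_n/a_k}\le C\theta^n .$$
Thus $r^\alpha Z_n(x)\to0$ uniformly as $r\to0$. Also $d(f^nx,f^ny)\le Cra_n$. Applying the first inequality of (6) at $x$ and the second at $y$ gives
$$D(x,r)\le C\,D(y,Cr)\quad\text{for all small }r.\tag{7}$$
By symmetry, (7) also holds for $y\in W^u_\ell(x)$.

*Step 3.* Any two points are joined by a uniformly bounded number of stable and unstable segments of length at most $\ell$. Indeed, the points reached from a fixed point in $j$ such steps form a compact set. By accessibility and Baire's theorem, one of these sets has interior. By continuity of the foliations and compactness, this interior is reached from every point in a bounded number of steps.

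So (7) holds for all $x,y\in M$. Integrate it with respect to $m$ in either variable, using $\int D(x,r)\,dm(x)\asymp r^3$. This gives $D(x,r)\asymp r^3$ for all $x$. Therefore $\nu=\rho m$ with $\rho\asymp1$, and $w_n=\rho\circ f^n/\rho$ almost everywhere for all $n\in\mathbb Z$. By continuity the $a_n$ are uniformly bounded, contrary to hypothesis. ∎

## 5. Distortion stays bounded for an infinite expected time

For $R>0$ and $S\ge1$, call $(x,n)$ an *$(R,S)$-window* if
$$\max_{0\le k\le n}w_k(x)\le Z_n(x)/R,\qquad \min\big(w_0(x),w_n(x)\big)\ge Z_n(x)/S .$$
Reversing time turns a window $(x,n)$ for $f$ into a window $(f^nx,n)$ for $f^{-1}$. In a window, $1\le Z_n\le S$ and $w_n\ge1/S$. So each point starts at most $S^2$ windows and, by symmetry, ends at most $S^2$ windows. Let $\Omega(R,S)$ be the set of starting points.

**Lemma 4.** *For all $y,R,S$ we have $m_{I_y}(\Omega(R,S))\le CS^Ce^{-cR}$.*

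*Proof.* We may assume that $R$ is large.

*Step 1: every window fails a test.* A *$u$-test* is a function $\mathcal A^u\varphi-2\varphi$ or $\varphi-2\mathcal A^u\varphi$, with $\varphi\ge0$ continuous. Define $s$-tests likewise. We claim that there are $\kappa>0$, $R_0$ and a finite set of tests such that every window with $R\ge R_0$ satisfies
$$\sum_{k=0}^nw_k(x)\,g(f^kx)\ge\kappa Z_n(x)\tag{8}$$
for some $g$ in this set.

Suppose not. Using a countable dense family of functions $\varphi$, we find windows with $R\to\infty$ for which the probabilities $Z_n^{-1}\sum_{k\le n}w_k\delta_{f^kx}$ converge to a measure $\nu$ with $\nu(g)\le0$ for every test. Then $\nu$ is $u$-regular and $s$-regular, since inequalities between measures extend from continuous to Borel nonnegative functions.

Moreover, $w_{k+1}=w_k\cdot w_1\circ f^k$, and the normalized end weights tend to zero. Hence $\nu(w_1\cdot\varphi\circ f)=\nu(\varphi)$ for all continuous $\varphi$. This contradicts Lemma 3 and proves the claim.

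*Step 2: failing a test is unlikely.* Fix a $u$-test $g$ from this finite set. Work on $(I_y,m_{I_y})$ with the filtration $\mathcal J_k$, and put $Y_k=w_k\cdot g\circ f^k$. We claim that, for a large fixed $L$ and all $k\ge L$,
$$|Y_k-\mathbb E(Y_k\mid\mathcal J_{k+L})|\le\tfrac\kappa4w_k,\qquad \mathbb E(Y_k\mid\mathcal J_{k-L})\le\tfrac\kappa4w_k .\tag{9}$$
The first inequality follows from (2) and uniform continuity of $g$.

For the second, take $J\in\mathcal J_{k-L}$ and $V=f^kJ$. On $J$ the conditional expectation equals the length integral $\int_Vg\rho$, where $\rho$ is $w_k\circ f^{-k}$ times the density of $m_V$. The function $\rho$ varies by a factor at most $2$ on subsegments of length $\ell$. By Fubini's theorem, each of $\int_V\rho\,\mathcal A^u\varphi$ and $\int_V\rho\varphi$ is at most twice the other, plus an endpoint error $C\sup\rho$. Thus $\int_Vg\rho\le C\sup\rho$.

The density of $m_V$ is at most $C\theta^L$, and $w_k$ varies on $J$ by a factor at most $2\Lambda^L$. So $\sup\rho\le C(\Lambda\theta)^L\min_Jw_k$. As $\Lambda\theta<1$, this proves (9).

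Put $X_k=\mathbb E(Y_k\mid\mathcal J_{k+L})-\mathbb E(Y_k\mid\mathcal J_{k-L})$. Along each residue class modulo $2L$, the $X_k$ are martingale differences. They have $\mathcal J_{k-L}$-measurable bounds $|X_k|\le b_k$ with $b_k\le Cw_k$.

Suppose a window satisfies (8), and $K\le Z_n<2K$. The first $L$ terms in (8) contribute at most $CZ_n/R$. For large $R$, (9) therefore gives
$$\sum_{k=L}^nX_k\ge\kappa K/4,\qquad \sum_{k=L}^nb_k^2\le CK^2/R .$$
Recall the maximal Azuma inequality for martingale differences with predictable bounds: the probability that at some time $\sum X_k\ge t$ and $\sum b_k^2\le v$ is at most $e^{-t^2/2v}$. Apply it to each residue class, and sum over dyadic $K\in[1,S]$. The starting points of windows satisfying (8) for $g$ then have $m_{I_y}$-measure at most $C(1+\log S)e^{-cR}$. By $u$-regularity, the same bound holds for $m$.

For an $s$-test, the same argument for $f^{-1}$ bounds the volume of the set of endpoints. Since $m$ is invariant and each point ends at most $S^2$ windows, passing to starting points costs a factor at most $S^2$. Together with Step 1, this gives
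$$m(\Omega(R,S))\le CS^3e^{-cR}.\tag{10}$$

*Step 3: passing to every leaf.* Let $\Omega_N$ be the set of starting points of $(R,S)$-windows with $n\le N$. Apply Lemma 2 with $\varepsilon=\frac12$ to $\mathcal S(y,S,N)$. If $J$ meets $\Omega_N$, then (3) and Lemma 2(b) give $J'\subset\Omega(R/4,4S)$. Thus
$$m_{I_y}(\Omega_N)\le C\,\big|\Omega(R/4,4S)\cap W^u_{2\ell}(y')\big|\quad\text{for all }y'\in B\big(y,\delta S^{-1/\alpha^2}\big).$$
Integrate over this ball, use $u$-regularity of $m$ and (10), and let $N\to\infty$. ∎

**Proposition 5.** *Suppose that $\lambda^c=0$. Then there are $y_0\in M$ and $K_1\ge1$ such that*
$$\sum_{n\ge1}m_{I_{y_0}}\{Z_n\le K_1\}=\infty .$$

*Proof.* The map $f$ is ergodic [BW]. Birkhoff sums of a mean-zero function are recurrent [At], so $Z_n\to\infty$ almost everywhere. For $K>1$, let $\tau$ be the first $n$ with $Z_n\ge K$. For $0<\gamma<1$, let
$$F_K=\Big\{\tau<\infty,\ \max_{0\le k\le\tau}w_k\le\gamma K\Big\}.$$

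*Step 1: for some $\gamma$, we have $m(F_K)\le\frac12$ for all $K$.* Put $\gamma_i=\gamma^{2^i}$. For $x\in F_K$ we have $Z_\tau\le2K$. We claim that there are $i\ge0$ and $[p,q]\subset[0,\tau]$ with
$$\sum_{k=p}^qw_k\ge3^{-i-1}K,\qquad \max_{p\le k\le q}w_k\le\gamma_iK,\qquad w_p,w_q>\gamma_i^2K .\tag{11}$$

Start with $[0,\tau]$ at stage $0$. At stage $i$ we have an interval of total weight at least $3^{-i}K$, with all weights at most $\gamma_iK$. Split off its maximal initial and final runs of weights at most $\gamma_{i+1}K$. If the middle part carries at least a third of the total, it satisfies (11). Otherwise, continue with a run that carries at least a third. The process stops because there are finitely many weights, all positive. This proves the claim.

By (11), $f^px\in\Omega(R_i,S_i)$, where $R_i=3^{-i-1}\gamma_i^{-1}$ and $S_i=2\gamma_i^{-2}$.

Fix $I_y$ and $i$. Let $G_p$ be the union of those $J\in\mathcal J_p$ that contain a point with $w_p>\gamma_i^2K$ and $Z_p\le2K$. On $G_p$ we have $w_p\ge\gamma_i^2K/2$ and $Z_p\le4K$. Hence $\sum_p1_{G_p}\le8\gamma_i^{-2}$.

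Each $f^pJ$ is covered by two segments of the form $I_z$, so Lemma 4 gives
$$m_{I_y}\big(G_p\cap f^{-p}\Omega(R_i,S_i)\big)\le CS_i^Ce^{-cR_i}\,m_{I_y}(G_p).$$
Summing over $p$ and $i$,
$$m_{I_y}(F_K)\le C\sum_{i\ge0}\gamma_i^{-C}\exp\big(-c\,3^{-i}\gamma_i^{-1}\big).$$
The right side is independent of $y$ and $K$, and tends to zero with $\gamma$. Step 1 follows from $u$-regularity of $m$.

*Step 2: divergence for volume.* We always have $Z_\tau\le C_1K$, where $C_1=1+\max w_1$. So for almost every $x\notin F_K$ there is $k$ with
$$\gamma K<w_k(x)\le Z_k(x)\le C_1K .$$
For $K=(2C_1/\gamma)^j$, $j\ge1$, different values of $j$ give different values of $k$. Therefore
$$\sum_km\{Z_k/w_k\le C_1/\gamma\}\ge\sum_j\tfrac12=\infty .$$
Now $Z_k(x)/w_k(x)$ is the sum $Z_k$ for $f^{-1}$, evaluated at $f^kx$. All our hypotheses are symmetric under time reversal. Applying the argument to $f^{-1}$, we obtain $K_0\ge1$ with
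$$\sum_nm\{Z_n\le K_0\}=\infty .$$

*Step 3: divergence on one segment.* By $u$-regularity, the function $U(y)=\sum_{n\ge1}m_{I_y}\{Z_n\le K_0\}$ has infinite integral. Choose $y_j\to y_\infty$ with $U(y_j)\to\infty$. For large $j$ and all $n\ge1$, Lemma 2 applied to $\mathcal S(y_j,K_0,n)$, together with (3), gives
$$m_{I_{y_j}}\{Z_n\le K_0\}\le C\,\big|\{Z_n\le2K_0\}\cap W^u_{2\ell}(y_\infty)\big| .$$
So the right side has infinite sum over $n$. Take $K_1=2K_0$, and let $I_{y_0}$ be a half of $W^u_{2\ell}(y_\infty)$ on which the sum diverges. ∎

## 6. Proofs of Theorems C and A

By [BW], an accessible conservative $C^2$ partially hyperbolic diffeomorphism with one-dimensional center has the K-property. If $\lambda^c\ne0$, it is Bernoulli by [Pe]. Assume from now on that $\lambda^c=0$.

### 6.1. The coupling

For unstable segments $W,W'$, let $d_n(W,W')$ be the infimum of $\frac1n\mathbb E\sum_{k<n}d(f^kx,f^kx')$ over all couplings $(x,x')$ of $m_W$ and $m_{W'}$.

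**Proposition 6.** *For every $\varepsilon\in(0,\frac12]$ there is a Borel set $B$ with $m(B)\le\varepsilon$ such that, for all $W,W'$ and $n\ge1$,*
$$d_n(W,W')\le C\varepsilon+\frac Cn\sum_{k<n}(m_W+m_{W'})(f^{-k}B)+\frac{C(\varepsilon,|W|,|W'|)}n .$$
*The constant $C$ in the first two terms does not depend on $\varepsilon$.*

*Proof.* Call a segment *standard* if its length lies in $[\ell,5\ell]$. Every segment of length at least $\ell$ can be cut into standard ones.

A *move* from $(W,W')$ is a finitely valued random triple $(\tau,V,V')$, with $\tau\ge1$ and standard segments $V\subset f^\tau W$, $V'\subset f^\tau W'$, such that
$$\mathbb E\,f_*^{-\tau}m_V=m_W,\qquad \mathbb E\,f_*^{-\tau}m_{V'}=m_{W'} .$$
Its *duration* is $\tau$. Its *cost* is the supremum of $\sum_{k<\tau}d(f^kx,f^kx')$ over $x\in f^{-\tau}V$ and $x'\in f^{-\tau}V'$. In a *plain* move, $\tau$ is fixed; we cut both images into standard segments and choose one of each independently, according to mass.

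*Ready segments.* Take $y_0,K_1$ from Proposition 5 and $\delta=\delta(\varepsilon)$ from Lemma 2. Let $O=B(y_0,\delta K_1^{-1/\alpha^2})$.

Since $\lambda^c=0$, the Pesin unstable manifolds are the leaves of $W^u$. By [LY, Theorem B], measurable unions of these manifolds belong to the Pinsker algebra, which is trivial by the K-property. So almost every leaf meets $O$.

Choose $\rho$ such that $B_0=\{z:W^u_\rho(z)\cap O=\emptyset\}$ has volume at most $\varepsilon$. Choose $L\ge1$ with $\theta^{-L}\ell/3\ge\rho+3\ell$, and put $B=f^{-L}B_0$.

Call a standard segment $W$ *ready* if $f^LW\supset W^u_{3\ell}(y)$ for some $y\in O$. If $W$ is not ready, its middle third lies in $B$, so
$$m_W(B)\ge c .\tag{12}$$

*A long move.* Put $I=I_{y_0}$, $\mathcal S=\mathcal S(y_0,K_1,N)$ and
$$T=\sum_{J\in\mathcal S}n(J)\,m_I(J).$$
By (3) and Proposition 5, $T\to\infty$ as $N\to\infty$.

Let $W^1,W^2$ be ready. Lemma 2 gives segments $I^i\subset f^LW^i$ with partitions $\{J^i:J\in\mathcal S\}$. Both components of $f^LW^i\setminus I^i$ have length at least $\ell$. Also $m_{f^LW^i}(I^i)\ge p$, where $p\in(0,1)$ depends on $L$ but not on $N$ or on the segments. Fix $N$ so that $\varepsilon pT\ge L+1$. The long move has three kinds of outcome.

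1. With probability $p(1-\varepsilon)m_I(J)$, for each $J\in\mathcal S$, take duration $L+n(J)$ and the segments $f^{n(J)}J^1$ and $f^{n(J)}J^2$.

2. With probability $p\varepsilon$, choose $J_1,J_2\in\mathcal S$ independently, with
$$\mathbb P(J_i=J)=\varepsilon^{-1}\big(m_{I^i}(J^i)-(1-\varepsilon)m_I(J)\big)\in[0,2m_I(J)].$$
Let $n'=\max(n(J_1),n(J_2))$ and take duration $L+n'$. Cut each $f^{n'}(J_i^{\,i})$ into standard segments and choose one according to mass.

3. With probability $1-p$, take duration $L$. Each measure $(m_{f^LW^i}-p\,m_{I^i})/(1-p)$ is a finite convex combination of measures of standard segments. Choose a segment accordingly.

The marginals are correct by construction. The expected duration is at least $pT/2$. By Lemma 2(b), the cost in case 1 is at most $CL+2\varepsilon n(J)+C$. In case 2, the conditional expectation of $n'$ is at most $4T$. Hence
$$\mathbb E(\text{cost})\le C(L+1+\varepsilon pT)\le C\varepsilon\,\mathbb E(\text{duration}).\tag{13}$$

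*Iteration.* Begin with one plain move, long enough that both images have length at least $\ell$. Afterwards make a long move whenever both current segments are ready. Otherwise make a plain move of duration $1$.

Pulled back to time $0$, the successive segments shrink to points $x,x'$ with laws $m_W,m_{W'}$. Given the history up to a move that starts at time $k$ from $(V,V')$, the laws of $f^kx$ and $f^kx'$ are $m_V$ and $m_{V'}$. By (12), the probability that a non-initial plain move starts at time $k$ is at most $C(m_W+m_{W'})(f^{-k}B)$.

The long moves that start before time $n$ have total duration at most $n+L+N$. Applying (13) conditionally at the start of each, their total expected cost is at most $C\varepsilon(n+L+N)$. Adding the costs of all moves that start before time $n$ proves the proposition. ∎

### 6.2. Proof of Theorem C

Let $\mathcal P$ be a finite partition with small diameter and piecewise smooth boundaries, and let $\mathcal P^-=\bigvee_{k\ge1}f^k\mathcal P$. Write $\bar d_n(\mu,\mu')$ for Ornstein's distance between the laws of the name $(\mathcal P(f^kx))_{0\le k<n}$ under $\mu$ and $\mu'$. It is the least expected proportion of disagreements in a coupling. The partition is very weak Bernoulli if
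$$\int\bar d_n\big(m(\cdot\mid\mathcal P^-)(y),\,m\big)\,dm(y)\to0 ,\tag{14}$$
and it then generates a Bernoulli factor [OW, Sh].

Let $\zeta(y)$ be the connected component of $y$ in $W^u(y)\cap\mathcal P^-(y)$, in the leaf topology. The $\eta$-neighborhood $N_\eta$ of the boundaries of $\mathcal P$ has volume $O(\eta)$. By backward contraction and Borel–Cantelli, $\zeta(y)$ is a nondegenerate bounded segment for almost every $y$. So $\zeta$ is a measurable partition refining $\mathcal P^-$, with conditional measures $m_{\zeta(y)}$.

If two points lie in different elements of $\mathcal P$, then they are at least $\eta$ apart or the first lies in $N_\eta$. Thus
$$\bar d_n(m_W,m_{W'})\le\eta^{-1}d_n(W,W')+\frac1n\sum_{k<n}m_W(f^{-k}N_\eta).$$
Insert Proposition 6 and integrate. Since $\bar d_n\le1$, the last error term of that proposition can be truncated, and it disappears by dominated convergence. We obtain
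$$\limsup_n\iint\bar d_n(m_{\zeta(y)},m_{\zeta(y')})\,dm(y)\,dm(y')\le C\varepsilon/\eta+m(N_\eta).$$
Let $\varepsilon\to0$ and then $\eta\to0$. Convexity of $\bar d_n$ gives (14).

Finally, take an increasing sequence of such partitions with diameters tending to zero. An increasing limit of Bernoulli factors is Bernoulli [OW], so $f$ is Bernoulli. ∎

### 6.3. Proof of Theorem A

Let $f$ be as in Theorem A, with linear part $A$ and a lift $F$ to $\mathbb R^3$. There is a continuous map $H$, at bounded distance from the identity, with $HF=AH$. The map $f$ has a center foliation, and $H$ maps each lifted center leaf onto a line parallel to the center eigenspace of $A$ [Po, Ur]. Take a center arc $\gamma$ whose endpoints have different images under $H$. Then
$$|F^n\gamma|\ge c\,e^{n\lambda_2}-C\qquad(n\in\mathbb Z).\tag{15}$$
Since $\lambda_2\ne0$, the $a_n$ are unbounded.

By [HU, GS], $f$ is accessible or Anosov. In the first case Theorem C applies. In the second case $f$ is a conservative $C^2$ Anosov diffeomorphism, and these are classically Bernoulli. ∎

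## 7. Proof of Theorem B

By Theorem A, all the maps in question are Bernoulli, so it suffices to study $(\lambda^u,\lambda^c,\lambda^s)$.

### 7.1. Necessity

The outer inequalities of (1) are due to [MT]; here is the argument. Lifted unstable leaves are quasi-isometrically embedded [BBI]. Using $H$, we get $|f^nI_y|\le Ce^{n\lambda_1}$. Hence $\int u_n\,dm\le Ce^{n\lambda_1}$, and Jensen's inequality gives $\lambda^u\le\lambda_1$. Symmetrically, $\lambda^s\ge\lambda_3$.

For the inner inequalities, pass to the inverse if necessary so that $\lambda_2>0$. Then $\lambda^s<0<\lambda_2$. By (15) and absolute partial hyperbolicity, $e^{\lambda_2}\le\max a_1<\min u_1$. So $\lambda_2<\lambda^u$.

### 7.2. The construction

Parametrize spectra by
$$(\xi_1,\xi_2,\xi_3)=(\lambda_1-p,\ \lambda_2+p-q,\ \lambda_3+q).$$
The strictly ordered triples satisfying (1) form a relatively open subset of the quadrant $p,q\ge0$. Let $(p_0,q_0)$ be the target. Choose a compact product of intervals $Q$ in this subset. Each factor is $\{0\}$ if the corresponding target coordinate is zero, and otherwise contains that coordinate in its interior. All estimates below are uniform on $Q$.

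Fix a small $\varepsilon>0$. Choose $L\ge1$ and a smooth 1-periodic function $\Phi$ with $-1\le\Phi''\le L$, and with $\Phi''=-1$ on an interval of length $1-\varepsilon$.

Next take a large integer $T$. By Rokhlin's lemma, regularity of $m$ and Vitali's covering theorem, there is a finite union $U$ of small disjoint open balls such that $U,AU,\dots,A^{T-1}U$ are disjoint and $m(U)\ge(1-\varepsilon)/T$. Take $\chi\in C_c^\infty(U,[0,1])$ equal to $1$ on smaller balls that fill a proportion $1-\varepsilon$ of $U$.

Use coordinates $(y_1,y_2,y_3)$ in an eigenbasis $e_1,e_2,e_3$ of $A$. Put
$$\omega(y)=y_1+y_2+y_3,\qquad v=\big(1-e^{-pT},\ e^{-pT}-e^{-qT},\ e^{-qT}-1\big).$$
Then $\omega(v)=0$, so the matrix $\mathsf N=v\otimes\omega$ has square zero. For a large frequency $j$, chosen last, define
$$\Psi(x)=j^{-2}\chi(x)\,\Phi(j\omega(x)),\qquad X=(\partial_{e_2}\Psi)\,v-(\partial_v\Psi)\,e_2 .\tag{16}$$
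Here $\omega(x)$ is computed in a lift of each ball. The field $X$ is divergence-free and supported in $U$. Let $h$ be its time-one map and put
$$f_{p,q}=A\circ h .$$
This map is conservative and isotopic to $A$.

Put $t(x)=\chi(x)\Phi''(j\omega(x))\in[-1,L]$. As $j\to\infty$,
$$X=O(j^{-1}),\qquad \omega(X)=O(j^{-2}),\qquad DX=t\,\mathsf N+O(j^{-1}).$$
So $t$ changes by $O(j^{-1})$ along the flow in unit time, and
$$Dh(x)=\mathrm{Id}+t(x)\mathsf N+O(j^{-1}).$$
For large $j$ we also have
$$(1-4\varepsilon)/T\le m\{t=-1\}\le m(U)\le1/T .\tag{17}$$

### 7.3. Absolute partial hyperbolicity

Write $f=f_{p,q}$. Returns of $f$ to $U$ take at least $T$ steps. So every orbit can be cut into blocks of lengths $n\in[T,2T)$, with visits to $U$ only at the starts of blocks. The derivative along a block is $A^n(\mathrm{Id}+t\mathsf N+O(j^{-1}))$ with $t\in[-1,L]$. Denote by $z$ the image of a vector $y$ under this matrix.

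Put
$$|y|_*=e^{pT}(|y_2|+|y_3|),\qquad \|y\|=|y_1|+|y|_*,\qquad \mathcal C=\{2L|y|_*\le|y_1|\},$$
and $\mu=\max(\lambda_2,\xi_2)$. The inner inequalities of (1) give
$$\mu<\xi_1,\qquad \lambda_3+p=\xi_2+(\xi_3-\lambda_2)<\mu .$$
We have $e^{pT}|v_2|\le\max(1,e^{(p-q)T})$, $|v_3|\le1$ and $n\ge T$. It follows that $e^{pT}|v_i|e^{n\lambda_i}\le e^{n\mu}$ for $i=2,3$. For large $j$, therefore,
$$|z|_*\le4Le^{n\mu}\|y\|\quad\text{for all }y.\tag{18}$$

The first coordinate of $(\mathrm{Id}+t\mathsf N)y$ is $(1+tv_1)y_1+tv_1(y_2+y_3)$. Here $1+tv_1\ge e^{-pT}$ and $|tv_1(y_2+y_3)|\le Le^{-pT}|y|_*$. So for large $j$,
$$\frac13\le\frac{|z_1|}{e^{n\lambda_1}(1+tv_1)|y_1|}\le2\qquad(0\ne y\in\mathcal C).\tag{19}$$
In particular, $|z_1|\ge\frac13e^{n\xi_1}|y_1|$ on $\mathcal C$.

For large $T$, (18) and (19) show that each block maps $\mathcal C$ into the smaller cone $\{4L|z|_*\le|z_1|\}$. On the other hand, if $z$ is not in the interior of $\mathcal C$, then (18) gives $\|z\|\le12L^2e^{n\mu}\|y\|$.

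Along each orbit, let $E^u$ be a limit of images of $\mathbb Re_1$ from block starts in the remote past. Let $E^{cs}$ be a limit of preimages of $\{y_1=0\}$ from block starts in the remote future. At every block start, $E^u$ lies in the smaller cone and $E^{cs}$ misses the interior of $\mathcal C$. So their angle is bounded below.

Given $\max(\mu,0)<\sigma_-<\sigma_+<\xi_1$, taking $T$ large absorbs the constants $3$ and $12L^2$. We obtain
$$\|Df^n|E^u\|\ge c\,e^{n\sigma_+},\qquad \|Df^n|E^{cs}\|\le Ce^{n\sigma_-}\qquad(n\ge0),$$
with $c,C$ independent of the point. Such a splitting is unique and continuous.

The map $f^{-1}$ is conjugate by $A$ to $A^{-1}h^{-1}$, and $Dh^{-1}=\mathrm{Id}-(t\circ h^{-1})\mathsf N+O(j^{-1})$. Replacing $v$ by $-v$ and reversing the coordinates interchanges $p$ and $q$. So the same argument gives a splitting $E^{cu}\oplus E^s$ with a uniform gap in growth rates inside $(\xi_3,\min(\lambda_2,\xi_2,0))$.

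Comparing rates gives $E^u\subset E^{cu}$ and $E^s\subset E^{cs}$. With $E^c=E^{cu}\cap E^{cs}$ and an adapted metric, $f$ is absolutely partially hyperbolic.

### 7.4. The exponents

The covector $dy_1$ does not vanish on $E^u$, so we may use it as a norm there. Outside $U$, the one-step multiplier in this norm is $e^{\lambda_1}$. On $U$ it is $e^{\lambda_1}(1+tv_1)$ up to a factor $3$, by (19). Hence
$$\lambda^u(f_{p,q})=\lambda_1+\int_U\log(1+tv_1)\,dm+O(1/T).$$
The integrand lies in $[-pT,\log(1+L)]$ and equals $-pT$ where $t=-1$. By (17),
$$|\lambda^u(f_{p,q})-(\lambda_1-p)|\le4\varepsilon p+\frac{\log(3+3L)}T .$$
The symmetric estimate holds for $|\lambda^s(f_{p,q})-(\lambda_3+q)|$. Thus the continuous map
$$\Theta(p,q)=\big(\lambda_1-\lambda^u(f_{p,q}),\ \lambda^s(f_{p,q})-\lambda_3\big)$$
can be made uniformly as close to the identity on $Q$ as we wish.

The function $\Psi$ does not depend on $(p,q)$. In the formula for $X$ in (16), replace it by a trigonometric polynomial that is sufficiently $C^3$-close. The maps $f_{p,q}$ become real-analytic, and remain conservative and isotopic to $A$. They change by a uniformly $C^1$-small amount. So they remain absolutely partially hyperbolic, $dy_1$ remains nonzero on $E^u$, and $\Theta$ remains close to the identity.

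If $p=0$, then $v_1=0$, so $dy_1(X)=0$ and $dy_1\circ Df=\pm e^{\lambda_1}dy_1$. Hence $\lambda^u=\lambda_1$ exactly. Likewise, $q=0$ gives $\lambda^s=\lambda_3$ exactly.

The Poincaré–Miranda theorem, applied to the nondegenerate factors of $Q$, now gives $(p,q)\in Q$ with $\Theta(p,q)=(p_0,q_0)$. Since the three exponents sum to zero, $f_{p,q}$ has the prescribed spectrum. ∎

## References

[AGP] F. Aurzada, N. Guillotin-Plantard, F. Pène, *Persistence probabilities for stationary increment processes*, Stochastic Process. Appl. 128 (2018).

[At] G. Atkinson, *Recurrence of co-cycles and random walks*, J. London Math. Soc. 13 (1976).

[BB] A. Baraviera, C. Bonatti, *Removing zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 23 (2003).

[BBI] M. Brin, D. Burago, S. Ivanov, *Dynamical coherence of partially hyperbolic diffeomorphisms of the 3-torus*, J. Mod. Dyn. 3 (2009).

[BKR] J. Bochi, A. Katok, F. Rodriguez Hertz, *Flexibility of Lyapunov exponents*, Ergodic Theory Dynam. Systems 42 (2022); arXiv:1908.07891.

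[BP] M. Brin, Ya. Pesin, *Partially hyperbolic dynamical systems*, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974).

[BW] K. Burns, A. Wilkinson, *On the ergodicity of partially hyperbolic systems*, Ann. of Math. 171 (2010).

[DKR] D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, *Exponential mixing implies Bernoulli*, Ann. of Math. 199 (2024).

[Do] D. Dolgopyat, *Limit theorems for partially hyperbolic systems*, Trans. Amer. Math. Soc. 356 (2004).

[Dou] M. Doucette, *The Bernoulli property for $PSL_2\mathbb R$ skew products over exponentially mixing base*, arXiv:2609.08017.

[GS] S. Gan, Y. Shi, *Rigidity of center Lyapunov exponents and $su$-integrability*, Comment. Math. Helv. 95 (2020); arXiv:1905.07896.

[HU] A. Hammerlindl, R. Ures, *Ergodicity and partial hyperbolicity on the 3-torus*, Commun. Contemp. Math. 16 (2014).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms, Part I*, Ann. of Math. 122 (1985).

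[MT] F. Micena, A. Tahzibi, *Regularity of foliations and Lyapunov exponents of partially hyperbolic dynamics on 3-torus*, Nonlinearity 26 (2013).

[OW] D. Ornstein, B. Weiss, *Geodesic flows are Bernoullian*, Israel J. Math. 14 (1973).

[Pe] Ya. Pesin, *Characteristic Lyapunov exponents and smooth ergodic theory*, Russian Math. Surveys 32 (1977).

[Po] R. Potrie, *Partial hyperbolicity and foliations in $\mathbb T^3$*, J. Mod. Dyn. 9 (2015).

[PSW] C. Pugh, M. Shub, A. Wilkinson, *Hölder foliations*, Duke Math. J. 86 (1997); *Hölder foliations, revisited*, J. Mod. Dyn. 6 (2012).

[PT] G. Ponce, A. Tahzibi, *Central Lyapunov exponent of partially hyperbolic diffeomorphisms of $\mathbb T^3$*, Proc. Amer. Math. Soc. 142 (2014); arXiv:1204.0994.

[PTV] G. Ponce, A. Tahzibi, R. Varão, *On the Bernoulli property for certain partially hyperbolic diffeomorphisms*, Adv. Math. 329 (2018); arXiv:1603.08605.

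[Sh] P. Shields, *The Ergodic Theory of Discrete Sample Paths*, Amer. Math. Soc., 1996.

[Ur] R. Ures, *Intrinsic ergodicity of partially hyperbolic diffeomorphisms with a hyperbolic linear part*, Proc. Amer. Math. Soc. 140 (2012).
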